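\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Conformal manifolds without Poincar\'e--Einstein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we ask whether every conformal class on a closed connected manifold which bounds is the conformal infinity of a Poincar\'e--Einstein manifold. Gursky and Han showed that this can fail when the manifold to be filled in is prescribed. We prove that it fails in every dimension $n\ge3$, for an open set of conformal classes, even if fillings of arbitrary topology are allowed. For $n\ge 4$ the examples can be taken simply connected. For $n=3$ an example is the product of the round projective plane with a circle of length at least $15$. The proof rests on a sharp inequality between distances in a filling and the Green function of the conformal Laplacian at infinity, and on a rigidity property of long necks.
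\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Dirichlet problem at infinity for Einstein metrics is a basic problem in conformal geometry and in the AdS/CFT correspondence (see, e.g. \cite{FG}, \cite{Wi}). Let $X$ be the interior of a compact connected $(n+1)$-manifold $\overline X$ with boundary $Y$, and let $\rho$ be a defining function of $Y$. A metric $g$ on $X$ is called Poincar\'e--Einstein if $\Ric_g=-ng$ and $\rho^2g$ extends to a $C^2$ metric on $\overline X$. The conformal class of $\rho^2g|_{TY}$, which we always assume to be smooth, is the conformal infinity of $g$, and $(X,g)$ is called a \emph{filling} of this class. The problem is to decide which conformal manifolds $(Y,[h])$ have a filling.

There are many existence results. Graham and Lee \cite{GL} filled all conformal classes near the round sphere, and their theorem was extended by Biquard \cite{Bi} and Lee \cite{Le}. Mazzeo and Pacard \cite{MP} constructed fillings of connected sums. For the continuity method in dimension $n=3$, see Anderson \cite{An08} and Chang and Ge \cite{CG}. Gursky and Sz\'ekelyhidi \cite{GS} solved the problem on a collar of $Y$ for every conformal class, so any obstruction has to be global.

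Much less is known about obstructions. Of course $Y$ has to bound. Witten and Yau \cite{WY} and Cai and Galloway \cite{CaGa} proved that $Y$ must be connected if one of its components has positive Yamabe constant. For connected $Y$, Gursky and Han \cite{GH} found conformal classes on $S^7$ which have no filling on the ball $B^8$, and Gursky, Han and Stolz \cite{GHS} turned this into an index obstruction on spin manifolds of dimension $4k$. Rigidity and uniqueness theorems also restrict the topology of a filling, see Qing \cite{Qi}, Dutta and Javaheri \cite{DJ}, Li, Qing and Shi \cite{LQS}, Chang, Ge, Jin and Qing \cite{CGJQ}, and Chang, Yang and Zhang \cite{CYZ}. These results exclude particular manifolds $X$. They leave open the following question: if $Y$ is connected and bounds, does every conformal class on $Y$ have a filling of \emph{some} topology?

We answer this question negatively in every dimension $n\ge 3$. Throughout, a closed manifold \emph{bounds} if it is the boundary of a compact manifold, orientable or not. Here is our main result.

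\begin{theorem}\label{thm1.1}
Let $N$ be a closed connected manifold which does not bound and which has a metric $h_N$ of positive scalar curvature. Let $Y^n$ $(n\ge3)$ be one of the following manifolds:
\begin{itemize}
\item[(1)] $Y=N\times B$, where $(B,h_B)$ is a closed connected Riemannian manifold of positive dimension;
\item[(2)] $Y=N\# N'$, where $N'$ is a closed connected manifold with a metric of positive scalar curvature.
\end{itemize}
Then there is a nonempty $C^2$-open set of metrics of positive scalar curvature on $Y$ whose conformal classes have no filling. In case (1) this set contains $h_N+L^2h_B$ for all large $L$.
\end{theorem}

The manifolds $\RP^2$ and $\CP^2$ have odd Euler characteristic, and $P=SU(3)/SO(3)$ has $w_2w_3\neq0$, so none of them bounds. On the other hand,
\[
\RP^2\times S^1,\qquad \CP^2\#\overline{\CP}{}^2,\qquad P\#\overline P,\qquad \CP^2\times S^{n-4}\quad(n\ge6)
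\]
do bound. Thus we obtain:

\begin{corollary}\label{cor1.2}
For every $n\ge 3$ there is a closed connected $n$-manifold which bounds and carries a nonempty open set of conformal classes without any filling. If $n\ge4$, it can be chosen simply connected and the boundary of a compact oriented manifold.
\end{corollary}

In the lowest dimension the argument gives an explicit example.

\begin{theorem}\label{thm1.3}
Give $\RP^2$ the metric of curvature $1$ and let $S^1_L$ be the circle of length $L$. If $L\ge15$, then the conformal class of $\RP^2\times S^1_L$ has no filling.
\end{theorem}

\begin{remark}
If $L\le 2\pi/\sqrt3$, then $\RP^2\times S^1_L$ is filled by the antipodal quotient of an AdS--Schwarzschild metric \cite{HP}. So the obstruction depends on the conformal class and not only on the manifold.
\end{remark}

\begin{remark}
Our three-dimensional examples are not orientable. We do not settle the question for orientable $3$-manifolds, see Section \ref{sec6}.
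\end{remark}

\begin{remark}
The volume comparison of \cite{DJ} and \cite{LQS} bounds the volume of balls in a filling from below by the Yamabe constant at infinity, through the scalar curvature of large geodesic spheres. Lemma \ref{lm3.2} below is a pointwise version of that estimate, and both cases of Theorem \ref{thm1.1} are derived from it. Theorem \ref{thm1.3} with an unspecified constant can also be obtained by applying the curvature pinching theorem of \cite{LQS} to the orientation cover of a filling. That argument does not apply to the orientable examples.
\end{remark}

\vskip 3mm
\noindent
\textbf{Organization:}

In section 2, we attach to each point of a filling a function and a measure on the conformal infinity. In section 3, we show that these functions are subsolutions of the Yamabe equation, and we bound them by the Green function (see Theorem \ref{thm3.1}). In section 4, we show that the cross-section of a long neck at infinity is contractible in every filling (see Theorem \ref{thm4.1}). Section 5 contains the proofs of Theorem \ref{thm1.1} and Theorem \ref{thm1.3}, and section 6 lists two open problems. A compactness lemma is proved in the appendix.

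\section{Renormalized distance functions}

Let $(X^{n+1},g)$, $n\ge3$, be a Poincar\'e--Einstein manifold and let $h$ be a smooth representative of its conformal infinity. For now $Y$ may be disconnected. By the regularity theorem of Chru\'sciel, Delay, Lee and Skinner \cite[Theorem A]{CDLS} and the expansion of Fefferman and Graham \cite{FG}, there is a $C^1$ collar $[0,\delta_0)\times Y$ of $Y$ in $\overline X$, smooth in the interior, on which
\[
g=x^{-2}(dx^2+h_x),\qquad h_x=h-x^2P_h+o(x^2).
\]
Here $P_h$ is the Schouten tensor of $h$, and the expansion may be differentiated in $x$. Put $r=\log(2/x)$. Then $|\nabla r|=1$ and
\begin{equation}\label{e2.1}
\nabla^2r=g-dr^2+O(x^2),\qquad \Delta r=n+\frac{2R_h}{n-1}e^{-2r}+o(e^{-2r}),
\end{equation}
where $R_h$ is the scalar curvature of $h$. If $h$ is replaced by $h'=e^{2\psi}h$, then $x'/x$ tends to $e^\psi$ at $Y$.

\begin{lemma}\label{lm2.1}
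For each $p\in X$, the function $d(p,\cdot)-r$ extends continuously to $Y$. Denote its boundary value by $b(p,\cdot)$. Then
\begin{itemize}
\item[(1)] $|b(p,y)-b(q,y)|\le d(p,q)$;
\item[(2)] for all $y\in Y$ and $s>0$ there is $q\in X$ with $d(p,q)=s$ and $b(q,y)=b(p,y)-s$;
\item[(3)] if $h$ is replaced by $e^{2\psi}h$, then $b$ is replaced by $b+\psi$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $r_0$ so large that $\{r\ge r_0\}$ does not contain $p$ and $\nabla^2r\ge\frac12(g-dr^2)$ there. Let $r(q)>r_0$ and consider a minimizing unit speed geodesic from $p$ to $q$. Measure the time $t$ from its last crossing of $\{r=r_0\}$. Then $a=\dot r$ satisfies $a(0)\ge0$ and $\dot a\ge\frac12(1-a^2)$, so $a\ge\tanh(t/2)$. Since $t\ge r-r_0$, we have $1-a\le 2e^{r_0-r}$ at $q$. By the first variation formula,
\[
-2e^{r_0-r}\le\partial_r\big(d(p,\cdot)-r\big)\le0
\]
almost everywhere on each curve $y={\rm const}$. Hence $d(p,(x,y))-r$ converges uniformly in $y$ as $x\to0$, which gives the continuous extension.

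Properties (1) and (3) follow from the definition. For (2), take the point at distance $s$ from $p$ on a minimizing geodesic from $p$ to $(x,y)$, and let $q$ be a limit of these points along a sequence $x\to0$.
\end{proof}

For $p\in X$ we define a positive continuous function and a measure on $Y$ by
\begin{equation}\label{e2.2}
v_p=e^{-\frac{n-2}{2}b(p,\cdot)},\qquad \mu_p=\frac{1}{|S^n|}\,v_p^{\frac{2n}{n-2}}\,dV_h ,
\end{equation}
where $|S^n|$ is the volume of the unit sphere. By Lemma \ref{lm2.1} (3), the metric $v_p^{4/(n-2)}h$ and the measure $\mu_p$ do not depend on the choice of $h$.

Let $V(R)$ be the volume of a ball of radius $R$ in $\bH^{n+1}$. The volume element of $g$ is $(1+o(1))2^{-n}e^{nr}dr\,dV_h$. By Lemma \ref{lm2.1}, for each $\epsilon>0$ and all large $R$ the boundary of $B(p,R)$ lies between the graphs $r=R-b(p,\cdot)\pm\epsilon$. Therefore $\Vol B(p,R)/V(R)\to\mu_p(Y)$ as $R\to\infty$, and the Bishop--Gromov inequality gives
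\begin{equation}\label{e2.3}
\mu_p(Y)\le\frac{\Vol B(p,R)}{V(R)}\le1,\qquad\forall R>0 .
\end{equation}

We also need the behavior of $b$ when $p$ is close to $Y$. Below $d_h=\infty$ between different components.

\begin{lemma}\label{lm2.2}
For each $\epsilon\in(0,1)$ there is $\delta=\delta(X,g,h,\epsilon)>0$ such that, for $p=(x,y)$ with $x<\delta$ and $y'\in Y$ with $\ell=d_h(y,y')$,
\begin{align}
2x\,e^{b(p,y')}&\ge\min\{x^2+(1-\epsilon)^2\ell^2,\ \delta^2\},\label{e2.4}\\
2x\,e^{b(p,y')}&\le x^2+(1+\epsilon)^2\ell^2\qquad\text{if the right hand side is less than }\delta^2.\label{e2.5}
\end{align}
In particular, as $p$ tends to a point $y_0\in Y$, we have $v_p\to0$ uniformly outside any neighborhood of $y_0$, and $\mu_p\to\delta_{y_0}$ weakly.
\end{lemma}

\begin{proof}
Choose $\delta$ such that $(1-\epsilon)^2h\le h_x\le(1+\epsilon)^2h$ for $x\le\delta$. In the hyperbolic upper half-plane, two points with heights $x,x'$ and horizontal separation $l$ are at distance
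\begin{equation}\label{e2.6}
\log\frac{x^2+l^2}{xx'}+o(1)\qquad\text{as }x'\to0 .
\end{equation}
Consider a path from $p$ to $(x',y')$. If it stays in $\{x\le\delta\}$, we apply the $1$-Lipschitz map $(\tilde x,\tilde y)\mapsto(\tilde x,(1-\epsilon)d_h(y,\tilde y))$ to the half-plane, and we see that its length is at least \eqref{e2.6} with $l=(1-\epsilon)\ell$. Otherwise its length is at least $\log(\delta^2/xx')$. Subtracting $\log(2/x')$ and letting $x'\to0$ gives \eqref{e2.4}.

For \eqref{e2.5}, take the geodesic of the half-plane with $l=(1+\epsilon)\ell$ and place it over a minimizing geodesic of $h$ from $y$ to $y'$. For small $x'$ this path stays in $\{x\le\delta\}$, and its length is at most \eqref{e2.6}.

The last assertion follows because $\int_{\bR^n}\big(2x/(x^2+|\xi|^2)\big)^nd\xi=|S^n|$ and $\epsilon$ is arbitrary.
\end{proof}

\section{Estimates on the conformal infinity}

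Let $L_h=-\Delta_h+\frac{n-2}{4(n-1)}R_h$ be the conformal Laplacian, and put $c_n=\frac{n(n-2)}4$. On a closed connected manifold of positive Yamabe constant, $L_h$ has a positive Green function $G$. We normalize it by
\[
L_hG(y,\cdot)=(n-2)|S^{n-1}|\,\delta_y ,
\]
so that $G\sim d_h^{2-n}$ near the diagonal, and we set $G=+\infty$ on the diagonal. The aim of this section is the following estimate, in which no constant depends on the filling.

\begin{theorem}\label{thm3.1}
Let $(X,g)$ be a filling of $(Y^n,[h])$, and assume that some component of $Y$ has positive Yamabe constant. Then $Y$ is connected, and
\begin{equation}\label{e3.1}
v_p(y_1)\,v_p(y_2)\le 2^{n-2}\,G(y_1,y_2),\qquad\forall p\in X,\ \forall y_1,y_2\in Y.
\end{equation}
\end{theorem}

\begin{remark}
The connectedness of $Y$ is the theorem of \cite{WY}, \cite{CaGa}, and \eqref{e3.1} is a quantitative form of it. In hyperbolic space, equality holds when $p$ lies on the geodesic from $y_1$ to $y_2$.
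\end{remark}

We first prove a lemma which needs no assumption on the Yamabe constant. It says that the continuous metric $v_p^{4/(n-2)}h$ has scalar curvature at most $n(n-1)$ in a weak sense.

\begin{lemma}\label{lm3.2}
For every Poincar\'e--Einstein manifold and every $p\in X$,
\begin{equation}\label{e3.2}
L_hv_p\le c_n\,v_p^{\frac{n+2}{n-2}}
\end{equation}
in the viscosity sense and in the sense of distributions.
\end{lemma}

\begin{proof}
Let a smooth function $\varphi$ touch $v_p$ from above at $y_0$. Without changing its $2$-jet at $y_0$, we may assume that $\varphi$ is defined on $Y$ and $\varphi>v_p$ on $Y\setminus\{y_0\}$. Put $h'=\varphi^{4/(n-2)}h$. The inequality $L_h\varphi\le c_n\varphi^{(n+2)/(n-2)}$ at $y_0$ is equivalent to
\begin{equation}\label{e3.3}
R_{h'}(y_0)\le n(n-1).
\end{equation}

Let $r'$ and $b'$ be the functions associated with $h'$. By Lemma \ref{lm2.1} (3), $b'(p,\cdot)\ge0$, with equality only at $y_0$. For large $T$, let $q_T$ be a point of $\{r'=T\}$ nearest to $p$. By Lemma \ref{lm2.1},
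\[
d(p,q_T)=T+o(1)\quad\text{and}\quad q_T\to y_0\qquad\text{as }T\to\infty .
\]
Near $q_T$, the function $r'-T$ is the signed distance to $\{r'=T\}$. Hence $d(p,\cdot)-r'$ has a local minimum at $q_T$. The Laplacian comparison theorem, in the barrier sense, now gives
\[
\Delta r'(q_T)\le n\coth d(p,q_T)=n+2ne^{-2T}+o(e^{-2T}).
\]
Comparing with \eqref{e2.1} and letting $T\to\infty$, we obtain \eqref{e3.3}.

Thus $-\Delta_hv_p\le F$ in the viscosity sense, where $F=c_nv_p^{(n+2)/(n-2)}-\frac{n-2}{4(n-1)}R_hv_p$ is continuous. For such a linear inequality, continuous viscosity subsolutions are distributional subsolutions (see \cite{Is}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3.1}]
Let $y_1$ lie in a component $Y_0$ of positive Yamabe constant, and extend $G(y_1,\cdot)$ by zero to the other components. Let $y_2\in Y\setminus\{y_1\}$ and put $q=(x,y_2)$. Applying the Green operator to \eqref{e3.2}, we get
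\[
v_q(y_1)\le\frac{c_n}{(n-2)|S^{n-1}|}\int_YG(y_1,\cdot)\,v_q^{\frac{n+2}{n-2}}\,dV_h .
\]
Fix $\epsilon\in(0,1)$ and write $m_x=\min\{x^2+(1-\epsilon)^2d_h(y_2,\cdot)^2,\delta^2\}$. By \eqref{e2.4} we have $v_q\le(2x/m_x)^{(n-2)/2}$, and so
\begin{equation}\label{e3.4}
(2x)^{-\frac{n-2}2}v_q(y_1)\le\frac{n}{|S^{n-1}|}\int_YG(y_1,\cdot)\,x^2m_x^{-\frac{n+2}2}\,dV_h .
\end{equation}
Outside any neighborhood of $y_2$, the factor $x^2m_x^{-(n+2)/2}$ is $O(x^2)$. The function $G(y_1,\cdot)$ is integrable and is continuous at $y_2$. Since
\[
\int_{\bR^n}\frac{n\,x^2}{(x^2+|\xi|^2)^{\frac{n+2}2}}\,d\xi=|S^{n-1}|,
\]
the right hand side of \eqref{e3.4} tends to $(1-\epsilon)^{-n}G(y_1,y_2)$ as $x\to0$.

On the other hand, for any fixed $p\in X$, Lemma \ref{lm2.1} gives
\[
b(q,y_1)\le b(p,y_1)+d(p,q)=b(p,y_1)+b(p,y_2)+\log(2/x)+o(1).
\]
Hence the left hand side of \eqref{e3.4} is at least $2^{2-n}v_p(y_1)v_p(y_2)-o(1)$. Letting $x\to0$ and then $\epsilon\to0$, we obtain \eqref{e3.1}. In particular $G(y_1,y_2)>0$, so $y_2\in Y_0$ and $Y$ is connected.
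\end{proof}

The first consequence is known \cite{WY}, \cite{CaGa}. We include its short proof.

\begin{corollary}\label{cor3.3}
Under the assumptions of Theorem \ref{thm3.1}, $H_n(\overline X;\bZ_2)=0$.
\end{corollary}

\begin{proof}
By Lefschetz duality this group is $H^1(\overline X,Y;\bZ_2)$. Since $Y$ is connected, this is the kernel of $H^1(\overline X;\bZ_2)\to H^1(Y;\bZ_2)$. A nonzero element of the kernel defines a connected double cover of $\overline X$ whose boundary consists of two copies of $Y$. This contradicts Theorem \ref{thm3.1}.
\end{proof}

The second consequence is that a filling can be retracted to its boundary up to a controlled error.

\begin{proposition}\label{prop3.4}
Let $(X,g)$ be a filling of $(Y,[h])$, where $R_h\ge n(n-1)\kappa>0$. Let $0<a<2^{2-n}\kappa^{\frac{n-2}2}$. Then there is a weakly continuous family of probability measures $\pi_p$ on $Y$, $p\in\overline X$, such that
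\begin{itemize}
\item[(1)] $\pi_y=\delta_y$ for $y\in Y$;
\item[(2)] $G(y_1,y_2)\ge a$ whenever $y_1$ and $y_2$ lie in the support of the same $\pi_p$.
\end{itemize}
\end{proposition}

\begin{proof}
For $p\in X$ let $M_p=\max_Yv_p$. The constant $M_p$ touches $v_p$ from above, so Lemma \ref{lm3.2} gives $c_n\kappa M_p\le c_nM_p^{(n+2)/(n-2)}$, that is, $M_p^2\ge\kappa^{(n-2)/2}$. Define $\tau\in(0,1)$ by $a=\tau^22^{2-n}\kappa^{(n-2)/2}$, and let $\pi_p$ be the probability measure proportional to
\[
(v_p-\tau M_p)_+\,dV_h .
\]
It depends continuously on $p\in X$ by Lemma \ref{lm2.1} (1). On its support we have $v_p\ge\tau\kappa^{(n-2)/4}$, so (2) follows from \eqref{e3.1}. By the same lower bound and Lemma \ref{lm2.2}, the support shrinks to $y$ as $p\to y\in Y$. Thus (1) extends the family continuously to $\overline X$.
\end{proof}

To use (2), we need to know that $G$ is small far from the diagonal.

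\begin{lemma}\label{lm3.5}
Let $(Y^n,h)$ be closed and connected, and suppose that
\begin{equation}\label{e3.5}
R_h\ge\Lambda^{-1},\qquad \Ric_h\ge-\Lambda h,\qquad \Vol B(y,1)\ge\Lambda^{-1}\quad\forall y\in Y.
\end{equation}
If $G(y_1,y_2)\ge a>0$, then $d_h(y_1,y_2)\le C(n,\Lambda)(1+a^{-1})$.
\end{lemma}

\begin{proof}
Let $u=G(y_1,\cdot)$. Integrating the equation of $u$ gives $\int_Yu\,dV_h\le C(n,\Lambda)$. Away from $y_1$ we have $\Delta_hu>0$. By the maximum principle, every component of $\{u>a/2\}$ contains $y_1$, so this set is connected. It contains $y_2$, hence it contains a point $z_j$ with $d_h(y_1,z_j)=3j$ for each integer $1\le j\le d_h(y_1,y_2)/3$. The balls $B(z_j,1)$ are disjoint. The mean value inequality for nonnegative subharmonic functions \cite{LS} and \eqref{e3.5} give
\[
\frac a2\le u(z_j)\le C(n,\Lambda)\int_{B(z_j,1)}u\,dV_h .
\]
Summing over $j$ proves the lemma.
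\end{proof}

\section{Long necks}

Let $h_0$ be the round metric on $S^n\subset\bR^{n+1}$, and put
\[
\Omega_\eta=\{y\in S^n:|y_{n+1}|<1-\eta\},\qquad S=\{y\in S^n:y_{n+1}=0\}.
\]
The domain $\Omega_\eta$ is conformal to a round cylinder with cross-section $S$, whose length tends to infinity as $\eta\to0$.

\begin{definition}\label{dfn4.0}
An \emph{$\eta$-neck} in a conformal manifold $Y^n$ is a smooth embedding $\Omega_\eta\subset Y$ such that $\|h-h_0\|_{C^2(\Omega_\eta)}\le\eta$ for some representative $h$ of the conformal class.
\end{definition}

In this section we prove the following theorem. It makes no assumption on $Y$ outside the neck.

\begin{theorem}\label{thm4.1}
There is $\eta=\eta(n)>0$ with the following property. If the conformal infinity of a Poincar\'e--Einstein manifold $(X^{n+1},g)$ contains an $\eta$-neck, then the inclusion $S\to\overline X$ is null-homotopic.
\end{theorem}

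We will compare $X$ with hyperbolic space by a barycenter map, a device due to Douady and Earle \cite{DE} and Besson, Courtois and Gallot \cite{BCG}. We use the ball model of $\bH^{n+1}$. For $\bH^{n+1}$ and $h_0$, the objects $b$, $v$, $\mu$ of section 2 are
\[
\beta(\zeta,y)=\log\frac{|\zeta-y|^2}{1-|\zeta|^2},\qquad V_\zeta=e^{-\frac{n-2}2\beta(\zeta,\cdot)},\qquad\nu_\zeta=\frac{1}{|S^n|}e^{-n\beta(\zeta,\cdot)}dV_{h_0},
\]
and $\nu_\zeta$ is a probability measure. Let $D=\{\zeta_{n+1}=0\}$ be the open equatorial disc. If $\zeta\in D$ and $|y_{n+1}|\ge\frac12$, then $e^{-\beta(\zeta,y)}\le4$. Hence we can fix a closed band $U=\overline\Omega_{\eta_0}$, depending only on $n$, such that
\begin{equation}\label{e4.1}
\nu_\zeta(U)\ge\tfrac34,\qquad\forall\zeta\in D.
\end{equation}

If $\sigma$ is a finite nonzero measure on $S^n$ without atoms, the function $\zeta\mapsto\int\beta(\zeta,y)\,d\sigma(y)$ is proper and has positive definite Hessian. Its unique critical point is the \emph{barycenter} of $\sigma$. The barycenter is equivariant under M\"obius transformations and depends continuously on $\sigma$ (see \cite{DE}, \cite{BCG}).

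Now let $Y$ contain an $\eta$-neck with $\eta<\eta_0$. Fix a smooth function $k:[0,\infty)\to[0,1]$ which equals $1$ near $0$ and is supported in $[0,1]$. For $p\in X$, let $\Phi(p)\in\bH^{n+1}$ be the barycenter of
\[
\sigma_p=\int_Xk(d(p,q))\,\mu_q|_{\Omega_\eta}\,dV_g(q),
\]
regarded as a measure on $S^n$. The map $\Phi$ is continuous, and
\begin{equation}\label{e4.2}
\Phi(p)\to y\qquad\text{as }p\to y\in\Omega_\eta .
\end{equation}
Indeed, $\sigma_p/\sigma_p(S^n)\to\delta_y$ by Lemma \ref{lm2.2}. At the barycenter, the unit vectors pointing to the points of $S^n$ have $\sigma_p$-average zero. This is impossible if $\Phi(p)$ stays away from $y$, because then the vectors pointing to a small neighborhood of $y$ are almost parallel.

\begin{proposition}\label{prop4.2}
Let $(X_i,g_i)$ be Poincar\'e--Einstein manifolds whose conformal infinities $Y_i$ contain $\eta_i$-necks $\Omega_i$, where $\eta_i\to0$. Let $p_i\in X_i$ satisfy $\mu_{p_i}(U)\ge\frac12$. Then, along a subsequence,
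\begin{itemize}
\item[(1)] $\Phi_i$ is a local diffeomorphism near $p_i$;
\item[(2)] $\mu_{p_i}|_{\Omega_i}-\nu_{\Phi_i(p_i)}\to0$ in total variation.
\end{itemize}
\end{proposition}

\begin{proof}
We pass to subsequences freely. Let $h_i$ be the representatives in Definition \ref{dfn4.0}.

\smallskip
\emph{Step 1: normalization.} We find M\"obius transformations $T_i$ and a finite set $Z\subset S^n$ with the following properties.
\begin{itemize}
\item[(a)] Each compact subset of $S^n\setminus Z$ lies in $T_i(\Omega_i)$ for large $i$, and the classes $(T_i)_*[h_i]$ have representatives $\hat h_i\to h_0$ in $C^2_{loc}(S^n\setminus Z)$.
\item[(b)] For $q\in X_i$, define $\hat v_q$ by $\hat v_q^{4/(n-2)}\hat h_i=(T_i)_*(v_q^{4/(n-2)}h_i)$. Then the functions $\hat v_{p_i}$ are locally uniformly bounded on $S^n\setminus Z$ and converge almost everywhere to $V_\zeta$ for some $\zeta\in\bH^{n+1}$.
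\end{itemize}
Note that \eqref{e2.3} and \eqref{e3.2} are conformally invariant. So Lemma \ref{lmA} applies to $\hat v_{p_i}$ as soon as we have (a) and the local bound. It then only remains to exclude the limit zero.

If the functions $v_{p_i}$ are locally uniformly bounded away from the two poles, we let $T_i$ be the identity and $Z$ the set of poles. The limit is not zero since $\mu_{p_i}(U)\ge\frac12$.

Otherwise there is a compact band on which $\max v_{p_i}\to\infty$. Take a slightly larger compact band $K$, and let $y_i$ maximize $d_{h_0}(y,\partial K)\,v_{p_i}(y)^{2/(n-2)}$ over $K$. Put
\[
\lambda_i=v_{p_i}(y_i)^{-\frac2{n-2}},\qquad d_i=d_{h_0}(y_i,\partial K).
\]
Then $d_i/\lambda_i\to\infty$, and $v_{p_i}\le2^{(n-2)/2}v_{p_i}(y_i)$ on the ball of radius $d_i/2$ about $y_i$. Use stereographic coordinates centered at $y_i$ and dilated by $\lambda_i^{-1}$. In these coordinates $\lambda_i^{-2}h_i$ converges to a Euclidean metric in $C^2_{loc}(\bR^n)$. The corresponding functions $\lambda_i^{(n-2)/2}v_{p_i}$ are locally uniformly bounded and equal $1$ at the origin. Identifying $\bR^n$ conformally with the complement of a point $Z$ in $S^n$, we obtain $T_i$ and $\hat h_i$. The limit is not zero by \eqref{eA.1}.

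\smallskip
\emph{Step 2: convergence to hyperbolic space.} Let $q_i\in X_i$ be at bounded distance from $p_i$. By Lemma \ref{lm2.1} (1), the ratio $\hat v_{q_i}/\hat v_{p_i}$ is bounded above and below by positive constants. By Lemma \ref{lmA}, every subsequence of $\hat v_{q_i}$ has a further subsequence converging to some $V_{\zeta'}$. Since $\nu_{\zeta'}$ has mass $1$ and $\mu_{q_i}(Y_i)\le1$, we conclude that $\mu_{q_i}(Y_i)\to1$. By \eqref{e2.3},
\[
\Vol B(q_i,R)/V(R)\to1\qquad\text{uniformly in }R>0 .
\]
By Anderson's theorem \cite[Theorem 3.2]{An90}, a Ricci curvature bound and almost Euclidean volume of small balls give a lower bound on the harmonic radius. As the metrics are Einstein, $(X_i,g_i,p_i)$ converges smoothly to a complete Einstein manifold. Its balls have volume $V(R)$, so it is hyperbolic space. We denote it by $(X_\infty,o)$, and we identify large balls of $X_i$ with domains in $X_\infty$ so that $p_i=o$.

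By a diagonal argument over a countable dense set of $X_\infty$ and Lemma \ref{lm2.1} (1), there is a map $z:X_\infty\to\bH^{n+1}$ such that $\hat v_{q_i}\to V_{z(q)}$ almost everywhere whenever $q_i\to q$. The densities converge locally in $L^1$ and no mass is left over. Therefore
\begin{equation}\label{e4.3}
\hat\mu_{i,q}:=(T_i)_*(\mu_q|_{\Omega_i})\to\nu_{z(q)}
\end{equation}
in total variation, locally uniformly in $q$.

\smallskip
\emph{Step 3: $z$ is an isometry.} By Lemma \ref{lm2.1} (1), we have $|\beta(z(q),y)-\beta(z(q'),y)|\le d(q,q')$ for all $y$. The supremum of the left hand side over $y$ is $d(z(q),z(q'))$. So $z$ is $1$-Lipschitz.

Let $y\in S^n\setminus Z$ be a point at which $\hat v_{p_i}(y)\to V_{z(o)}(y)$, and let $s>0$. By Lemma \ref{lm2.1} (2) there are points $q_i$ with
\[
d(p_i,q_i)=s,\qquad\hat v_{q_i}(y)=e^{\frac{n-2}2s}\,\hat v_{p_i}(y).
\]
Let $q$ be a limit point of $q_i$. By \eqref{eA.1} we have $\beta(z(q),y)\le\beta(z(o),y)-s$. Since also $d(z(o),z(q))\le s$, the point $z(q)$ is the point at distance $s$ on the ray from $z(o)$ to $y$. This holds for almost every $y$ and every $s$. Hence $z$ maps each closed ball about $o$ onto the closed ball of the same radius about $z(o)$. These two balls are isometric, and a surjective $1$-Lipschitz self-map of a compact metric space is an isometry \cite[Theorem 1.6.15]{BBI}. Thus $z$ is an isometry.

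\smallskip
\emph{Step 4: convergence of the barycenter maps.} By equivariance, $T_i\Phi_i(p)$ is the unique critical point in $\zeta$ of
\[
F_i(p,\zeta)=\int_{X_i}k(d_{g_i}(p,q))\int_{S^n}\beta(\zeta,y)\,d\hat\mu_{i,q}(y)\,dV_{g_i}(q).
\]
By Step 2, on any fixed ball the kernels $k(d_{g_i}(p,q))$ are smooth for large $i$ and converge smoothly. Together with \eqref{e4.3}, this shows that $F_i$ converges locally smoothly in $(p,\zeta)$ to
\[
F(p,\zeta)=\int_{X_\infty}k(d(p,q))\int_{S^n}\beta(\zeta,y)\,d\nu_{z(q)}(y)\,dV(q).
\]
Since $z$ is an isometry, the measure $\int k(d(p,q))\,\nu_{z(q)}\,dV(q)$ is invariant under all rotations about $z(p)$. So the critical point of $F(p,\cdot)$ is $z(p)$, and it is nondegenerate. By the implicit function theorem, $T_i\Phi_i\to z$ in $C^1$ near $o$. This proves (1). It also gives $T_i\Phi_i(p_i)\to z(o)$, so $\hat\mu_{i,p_i}-\nu_{T_i\Phi_i(p_i)}\to0$ in total variation by \eqref{e4.3}. Applying $T_i^{-1}$ proves (2).
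\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4.1}]
Consider the closed subset
\[
W=\{p\in X:\ \Phi(p)\in D,\ \mu_p(U)\ge\tfrac12\}
\]
of $X$. By Proposition \ref{prop4.2}, \eqref{e4.1} and an argument by contradiction, there is $\eta(n)>0$ such that, for $\eta=\eta(n)$ and every $p\in W$, the map $\Phi$ is a local diffeomorphism near $p$ and $\mu_p(U)>\frac12$. Then $W$ agrees with $\Phi^{-1}(D)$ near each of its points, and $\Phi:W\to D$ is a local homeomorphism.

The set $W$ is not empty. Indeed, take a short meridian arc $\gamma$ in the interior of $U$ which crosses $S$. For small $x$, we have $\mu_p(U)>\frac12$ on $\{x\}\times\gamma$ by Lemma \ref{lm2.2}, and the last coordinate of $\Phi$ changes sign along $\{x\}\times\gamma$ by \eqref{e4.2}.

Next, suppose that $p_j\in W$ and $p_j\to y\in Y$. Since $\mu_{p_j}\to\delta_y$ and $U$ is closed, we have $y\in U$. By \eqref{e4.2},
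\begin{equation}\label{e4.4}
\Phi(p_j)\to y .
\end{equation}
In particular $\Phi:W\to D$ is proper, and hence it is a covering map. As $D$ is simply connected, there is a continuous map $f:D\to W$ with $\Phi\circ f={\rm id}$.

Let $\zeta_j\in D$ tend to $y\in S$. No limit point of $f(\zeta_j)$ lies in $X$, because $\Phi$ is continuous. By \eqref{e4.4}, the only possible limit point in $Y$ is $y$. Thus $f$ extends to a continuous map $\overline D\to\overline X$ which is the inclusion on $S$.
\end{proof}

\section{Proof of the main theorem}

We treat the two cases of Theorem \ref{thm1.1} separately. The first one follows from an extension theorem for maps with small Lipschitz constant.

\begin{theorem}\label{thm5.1}
Let $(B,h_B)$ be a closed Riemannian manifold. There is $\epsilon=\epsilon(n,\Lambda,B)>0$ with the following property. If $(Y^n,h)$ satisfies \eqref{e3.5} and $(X,g)$ is a filling of $(Y,[h])$, then every $\epsilon$-Lipschitz map $f:Y\to B$ extends to a continuous map $\overline X\to B$.
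\end{theorem}

\begin{proof}
By Proposition \ref{prop3.4} and Lemma \ref{lm3.5}, there is a continuous family $\pi_p$, $p\in\overline X$, with $\pi_y=\delta_y$ on $Y$, whose supports have diameter at most $C(n,\Lambda)$. Embed $B$ smoothly in a Euclidean space and put
\[
F(p)=\int_Yf\,d\pi_p .
\]
Then $F$ is continuous on $\overline X$, it equals $f$ on $Y$, and its distance from $B$ is at most $C(n,\Lambda,B)\epsilon$. For small $\epsilon$ we compose $F$ with the retraction of a tubular neighborhood onto $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1} (1)]
For large $L$, the metrics $h_L=h_N+L^2h_B$ satisfy \eqref{e3.5} with a constant $\Lambda$ independent of $L$. Each such $h_L$ has a $C^2$-neighborhood in which \eqref{e3.5} holds with $2\Lambda$ and the projection $f:Y\to(B,h_B)$ is $(2/L)$-Lipschitz. Take $L>2/\epsilon(n,2\Lambda,B)$, and suppose that a metric in this neighborhood has a filling $(X,g)$.

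By Theorem \ref{thm5.1}, $f$ extends to a continuous map $F:\overline X\to B$. After an approximation which keeps the boundary values, we may assume that $F$ is smooth. Since $f$ is a submersion, the preimage of a regular value of $F$ is a compact manifold whose boundary is a fiber $N$ of $f$. This is impossible, because $N$ does not bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1} (2)]
By the connected sum construction of Gromov and Lawson \cite{GrLa}, $Y=N\#N'$ has metrics of positive scalar curvature in which the connecting sphere is the cross-section of a round cylinder. The cylinder can be made as long as we like. Hence there is a nonempty $C^2$-open set of metrics which have positive scalar curvature and contain an $\eta(n)$-neck whose equator $S$ is the connecting sphere. Suppose that one of them has a filling $(X,g)$.

Let $N^\circ\subset Y$ be the side of $S$ which is $N$ with an open ball removed. By Theorem \ref{thm4.1}, the inclusion $N^\circ\to\overline X$ extends to a continuous map $\iota:N\to\overline X$. Over $N^\circ$ we have $T\overline X=TN\oplus\bR$. The restriction $H^j(N;\bZ_2)\to H^j(N^\circ;\bZ_2)$ is injective for $j<n$. Therefore the Stiefel--Whitney classes satisfy
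\[
w_j(N)=\iota^*w_j(\overline X),\qquad\forall j<n .
\]
By Corollary \ref{cor3.3} we have $\iota_*[N]=0$ in $H_n(\overline X;\bZ_2)$. So every polynomial of degree $n$ in $w_1(N),\dots,w_{n-1}(N)$ vanishes on $[N]$.

The remaining number $w_n[N]$ vanishes as well. Indeed, by Wu's formula $w_n(N)=0$ if $n$ is odd, while for even $n$ the class $w_n(N)$ is the square of the Wu class of degree $n/2$, which is a polynomial in $w_1,\dots,w_{n/2}$. Thus all Stiefel--Whitney numbers of $N$ are zero. By Thom's theorem $N$ bounds (see \cite{MS}), a contradiction.
\end{proof}

Finally we carry out the first argument with explicit constants.

\begin{proof}[Proof of Theorem \ref{thm1.3}]
Let $Y=\RP^2\times(\bR/L\bZ)$ with $L\ge15$, and suppose that $(X,g)$ is a filling. Here $n=3$ and $R_h=2$, so $\kappa=\frac13$. Since $\frac14<\frac1{2\sqrt3}$, we can apply Proposition \ref{prop3.4} with $a=\frac14$.

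The cylinder $S^2\times\bR$ is conformal to $\bR^3\setminus\{0\}$, so its Green function between $(\omega,0)$ and $(\omega',t)$ is $(2\cosh t-2\langle\omega,\omega'\rangle)^{-1/2}$. Summing over the deck group, we get
\[
G\big(([\omega],0),([\omega'],t)\big)=\sum_{j\in\bZ}\sum_\pm\big(2\cosh(t+jL)\pm2\langle\omega,\omega'\rangle\big)^{-\frac12}\le\sum_{j\in\bZ}\frac1{\sinh(|t+jL|/2)} .
\]
If $L/3\le t\le L/2$, then $t\ge5$ and $L-t\ge7.5$. Using $\sinh(s+L/2)\ge e^{L/2}\sinh s$ for $s>0$, we find
\[
G\le\frac1{1-e^{-7.5}}\left(\frac1{\sinh2.5}+\frac1{\sinh3.75}\right)<0.22<a .
\]
Hence the support of each $\pi_p$ projects to a compact subset of $\bR/L\bZ$ of diameter less than $L/3$. Such a set lies in an arc of length less than $L/3$. Consequently
\[
F(p)=\int_Ye^{2\pi it/L}\,d\pi_p
\]
never vanishes, and $F/|F|:\overline X\to S^1$ extends the projection $Y\to S^1$. As before, the preimage of a regular value of a smooth approximation is a compact $3$-manifold with boundary $\RP^2$. This is impossible, since $\chi(\RP^2)$ is odd.
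\end{proof}

\section{Further questions}\label{sec6}

Both of our obstructions use a closed manifold of dimension at most $n$ which does not bound. All closed orientable surfaces and $3$-manifolds bound, so the method gives no orientable example for $n=3$.

\textbf{Question:} Is there a conformal class on a closed connected orientable $3$-manifold which has no filling? In particular, does the round $\RP^3$ have a filling?

\begin{remark}
The round $\RP^3$ is the conformal infinity of the orbifold $\bH^4/\{\pm1\}$. The question is whether a smooth filling exists as well.
\end{remark}

The constant $15$ in Theorem \ref{thm1.3} is not optimal, and the AdS--Schwarzschild metrics suggest a value for the best one.

\textbf{Question:} Is it true that $\RP^2\times S^1_L$ has a filling only if $L\le2\pi/\sqrt3$?

\appendix
\section{Subsolutions on the punctured sphere}

Here we prove the compactness lemma used in section 4. Write $2^*=\frac{2n}{n-2}$. We use the sharp Sobolev inequality
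\begin{equation}\label{eA.0}
\int_{S^n}\big(|\nabla v|^2+c_nv^2\big)\ge c_n|S^n|^{\frac2n}\Big(\int_{S^n}|v|^{2^*}\Big)^{\frac{n-2}n},\qquad\forall v\in W^{1,2}(S^n),
\end{equation}
in which equality holds exactly for the constant multiples of the functions $V_\zeta$ (see \cite{Au}, \cite{Li}).

\begin{lemma}\label{lmA}
Let $Z\subset S^n$ be finite. Let $h_i$ be smooth metrics on open sets which eventually contain each compact subset of $S^n\setminus Z$, and assume that $h_i\to h_0$ in $C^2_{loc}(S^n\setminus Z)$. Let $v_i\ge0$ be continuous functions, locally uniformly bounded on $S^n\setminus Z$, such that
\[
L_{h_i}v_i\le c_nv_i^{2^*-1}\ \text{ in the sense of distributions},\qquad\int v_i^{2^*}dV_{h_i}\le|S^n| .
\]
Then a subsequence converges almost everywhere, and in $L^s_{loc}(S^n\setminus Z)$ for all $s<\infty$, to a function $v$ which is either $0$ or $V_\zeta$ for some $\zeta\in\bH^{n+1}$. Moreover, along any such subsequence,
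\begin{equation}\label{eA.1}
\limsup_{i\to\infty}v_i(y)\le v(y),\qquad\forall y\in S^n\setminus Z .
\end{equation}
\end{lemma}

\begin{proof}
On compact subsets of $S^n\setminus Z$, the functions $v_i$ are bounded and satisfy $\Delta_{h_i}v_i\ge-C$. Hence they belong to $W^{1,2}_{loc}$. For $\chi\in C_c^\infty(S^n\setminus Z)$, we test the inequality with $\chi^2v_i$ and get
\begin{equation}\label{eA.2}
\int\Big(|\nabla(\chi v_i)|^2+\frac{n-2}{4(n-1)}R_{h_i}\chi^2v_i^2\Big)dV_{h_i}\le\int\big(c_n\chi^2v_i^{2^*}+|\nabla\chi|^2v_i^2\big)dV_{h_i}.
\end{equation}
So $v_i$ is bounded in $W^{1,2}_{loc}$. A subsequence converges weakly in $W^{1,2}_{loc}$, almost everywhere, and in every $L^s_{loc}$ to some $v\ge0$. The limit satisfies \eqref{eA.2} for the metric $h_0$, and
\[
I:=\int_{S^n}v^{2^*}\le|S^n| .
\]

Choose logarithmic cut-off functions $0\le\chi_j\le1$ around $Z$ with $\chi_j\to1$ almost everywhere and $\|\nabla\chi_j\|_{L^n}\to0$. By H\"older's inequality, $\int|\nabla\chi_j|^2v^2\to0$. Therefore $v\in W^{1,2}(S^n)$ and
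\[
\int_{S^n}\big(|\nabla v|^2+c_nv^2\big)\le c_nI .
\]
If $v\ne0$, then \eqref{eA.0} gives $I\ge|S^n|$. So $I=|S^n|$ and equality holds in \eqref{eA.0}. Thus $v$ is a positive multiple of some $V_\zeta$, and the value of $I$ shows that $v=V_\zeta$.

Finally, fix $y\notin Z$. Near $y$ the metrics $h_i$ have uniformly bounded curvature and a uniform lower bound on the injectivity radius. The mean value inequality gives, for small $\rho$,
\[
v_i(y)\le\frac1{\Vol B_{h_i}(y,\rho)}\int_{B_{h_i}(y,\rho)}v_i\,dV_{h_i}+C\rho^2,
\]
with $C$ independent of $i$ and $\rho$. Letting $i\to\infty$ and then $\rho\to0$, and using that $v$ is continuous, we obtain \eqref{eA.1}.
\end{proof}

\begin{thebibliography}{CDLS05}

\bibitem[An90]{An90} M. T. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds. Invent. Math. 102 (1990), 429--445.

\bibitem[An08]{An08} M. T. Anderson, Einstein metrics with prescribed conformal infinity on 4-manifolds. Geom. Funct. Anal. 18 (2008), 305--366.

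\bibitem[Au76]{Au} T. Aubin, Probl\`emes isop\'erim\'etriques et espaces de Sobolev. J. Differential Geom. 11 (1976), 573--598.

\bibitem[BCG95]{BCG} G. Besson, G. Courtois, S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem[Bi00]{Bi} O. Biquard, M\'etriques d'Einstein asymptotiquement sym\'etriques. Ast\'erisque 265 (2000).

\bibitem[BBI01]{BBI} D. Burago, Y. Burago, S. Ivanov, A course in metric geometry. Graduate Studies in Mathematics 33, American Mathematical Society, 2001.

\bibitem[CG99]{CaGa} M. Cai, G. J. Galloway, Boundaries of zero scalar curvature in the AdS/CFT correspondence. Adv. Theor. Math. Phys. 3 (1999), 1769--1783.

\bibitem[CG25]{CG} S.-Y. A. Chang, Y. Ge, On the problem of filling by a Poincar\'e--Einstein metric in dimension 4. arXiv:2509.18430.

\bibitem[CGJQ21]{CGJQ} S.-Y. A. Chang, Y. Ge, X. Jin, J. Qing, On compactness conformally compact Einstein manifolds and uniqueness of Graham--Lee metrics, III. arXiv:2107.03075.

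\bibitem[CYZ25]{CYZ} S.-Y. A. Chang, P. Yang, R. Zhang, On the Poincar\'e--Einstein manifolds with cylindrical conformal infinity. arXiv:2509.20325.

\bibitem[CDLS05]{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee, D. N. Skinner, Boundary regularity of conformally compact Einstein metrics. J. Differential Geom. 69 (2005), 111--136.

\bibitem[DE86]{DE} A. Douady, C. J. Earle, Conformally natural extension of homeomorphisms of the circle. Acta Math. 157 (1986), 23--48.

\bibitem[DJ10]{DJ} S. Dutta, M. Javaheri, Rigidity of conformally compact manifolds with the round sphere as the conformal infinity. Adv. Math. 224 (2010), 525--538.

\bibitem[FG12]{FG} C. Fefferman, C. R. Graham, The ambient metric. Annals of Mathematics Studies 178, Princeton University Press, 2012.

\bibitem[GL91]{GL} C. R. Graham, J. M. Lee, Einstein metrics with prescribed conformal infinity on the ball. Adv. Math. 87 (1991), 186--225.

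\bibitem[GL80]{GrLa} M. Gromov, H. B. Lawson, The classification of simply connected manifolds of positive scalar curvature. Ann. of Math. (2) 111 (1980), 423--434.

\bibitem[GH17]{GH} M. J. Gursky, Q. Han, Non-existence of Poincar\'e--Einstein manifolds with prescribed conformal infinity. Geom. Funct. Anal. 27 (2017), 863--879.

\bibitem[GHS21]{GHS} M. J. Gursky, Q. Han, S. Stolz, An invariant related to the existence of conformally compact Einstein fillings. Trans. Amer. Math. Soc. 374 (2021).

\bibitem[GS17]{GS} M. J. Gursky, G. Sz\'ekelyhidi, A local existence result for Poincar\'e--Einstein metrics. arXiv:1712.04017.

\bibitem[HP83]{HP} S. W. Hawking, D. N. Page, Thermodynamics of black holes in anti-de Sitter space. Comm. Math. Phys. 87 (1983), 577--588.

\bibitem[Is95]{Is} H. Ishii, On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions. Funkcial. Ekvac. 38 (1995), 101--120.

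\bibitem[Le06]{Le} J. M. Lee, Fredholm operators and Einstein metrics on conformally compact manifolds. Mem. Amer. Math. Soc. 183 (2006), no. 864.

\bibitem[LQS17]{LQS} G. Li, J. Qing, Y. Shi, Gap phenomena and curvature estimates for conformally compact Einstein manifolds. Trans. Amer. Math. Soc. 369 (2017), 4385--4413.

\bibitem[LS84]{LS} P. Li, R. Schoen, $L^p$ and mean value properties of subharmonic functions on Riemannian manifolds. Acta Math. 153 (1984), 279--301.

\bibitem[Li83]{Li} E. H. Lieb, Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities. Ann. of Math. (2) 118 (1983), 349--374.

\bibitem[MP06]{MP} R. Mazzeo, F. Pacard, Maskit combinations of Poincar\'e--Einstein metrics. Adv. Math. 204 (2006), 379--412.

\bibitem[MS74]{MS} J. Milnor, J. Stasheff, Characteristic classes. Annals of Mathematics Studies 76, Princeton University Press, 1974.

\bibitem[Qi03]{Qi} J. Qing, On the rigidity for conformally compact Einstein manifolds. Int. Math. Res. Not. 2003, no. 21, 1141--1153.

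\bibitem[Wi98]{Wi} E. Witten, Anti de Sitter space and holography. Adv. Theor. Math. Phys. 2 (1998), 253--291.

\bibitem[WY99]{WY} E. Witten, S.-T. Yau, Connectedness of the boundary in the AdS/CFT correspondence. Adv. Theor. Math. Phys. 3 (1999), 1635--1655.

\end{thebibliography}

\end{document}
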